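# The sharp exponent in the $W^{2,\varepsilon}$ estimate in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal exponent in the $W^{2,\varepsilon}$ estimate for supersolutions of uniformly elliptic equations in nondivergence form, for every dimension $n$ and every ellipticity ratio $K$, including the endpoint. The exponent is asymptotic to $n(n-1)^nK^{1-n}$, which proves a conjecture of Mooney. We show that the optimal exponent in the weak Harnack inequality has the same asymptotics, and we compute it exactly in the plane. The method resembles the fictitious-dimension reduction of Parviainen and Vázquez for radial functions.

## 1. Introduction

Let $n\ge2$ and $K=\Lambda/\lambda>1$. A *supersolution* is a continuous viscosity solution of $\mathcal M^-_{\lambda,\Lambda}(D^2u)\le0$, where $\mathcal M^-$ is Pucci's minimal operator. Equivalently, $D^2u$ lies, in the viscosity sense, in the cone
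$$\mathcal C=\{M\in\mathrm{Sym}(n):\ \operatorname{tr}M^+\le K\operatorname{tr}M^-\}.$$
Note that $M\le M'\in\mathcal C$ implies $M\in\mathcal C$. For $u$ on $B_1$, let $\Theta_u(x)$ be the infimum of all $t\geq0$ such that a paraboloid with Hessian $-tI$ lies below $u$ in $B_1$ and touches it at $x$.

The $W^{2,\varepsilon}$ estimate of Lin and Caffarelli [L, CC] says that bounded supersolutions satisfy
$$|\{\Theta_u>t\}\cap B_{1/2}|\le C(\|u\|_\infty/t)^{\varepsilon}$$
for some $\varepsilon=\varepsilon(n,K)>0$. Armstrong, Silvestre and Smart [ASS] showed that $\varepsilon$ is a lower bound for the codimension of the singular set of solutions of fully nonlinear equations, and asked for its optimal value.

The Krylov–Safonov weak Harnack inequality raises a parallel question. Let $p_*(n,K)$ be the supremum of all $p>0$ such that
$$\int_{B_{1/2}}u^p\le C\Big(\inf_{B_{1/2}}u\Big)^p$$
for every nonnegative supersolution in $B_1$.

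### Previous results

- [ASS] proved $\varepsilon\le2/(K+1)$ and conjectured equality.
- Le [Le] proved that one can take $\varepsilon\ge c_nK^{-1-n}$.
- Mooney [M] improved this to $\varepsilon\ge\frac14(2nK)^{1-n}$ and proved $p_*\ge\frac18(2nK)^{1-n}$. He conjectured that the order $K^{1-n}$ for $\varepsilon$ is optimal in every dimension [M, Remark 2.2].
- Nascimento and Teixeira [NT1] proved $\varepsilon\le n/(1+(n-1)K)$ with radial examples, disproving the conjecture of [ASS] for $n\ge3$. They also improved the planar lower bound [NT2].
- The recent preprint [LD] settles the conjecture of [ASS] in the plane and gives the sharp exponent in a three-dimensional regime.
- The radial fundamental solution gives the classical bound $p_*\le n/((n-1)K-1)$.

To my knowledge, the optimal $\varepsilon$ was unknown for all $n\ge4$ and $K>1$. For $n\geq3$, even the orders of magnitude of $\varepsilon$ and $p_*$ were only known to lie between $K^{1-n}$ and $K^{-1}$.

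### New results

For $1\le m\le n-1$ put
$$b_m=\frac{(n-m)K}{m},\qquad d_m=1+b_m .$$
Let $\varepsilon_m$ be the unique root in $(0,1)$ (see Lemma 4) of
$$\int_0^1\tau^{-\varepsilon}\,\frac{d}{d\tau}\Big[(1+b_m\tau)^m(1-\tau)^{n-m}\Big]\,d\tau=0,$$
and set $\varepsilon_*=\min_m\varepsilon_m$.

**Theorem 1.** *The optimal exponent in the $W^{2,\varepsilon}$ estimate is $\varepsilon_*$, and it is attained.*

*(a) Every nonnegative supersolution in $B_1$ satisfies*
$$|\{\Theta_u>t\}\cap B_{1/2}|\le C(n,K)\Big(t^{-1}\inf_{B_{1/2}}u\Big)^{\varepsilon_*}\qquad(t>0).$$

*(b) There are a supersolution $u\in C^1(\mathbb R^n)$ and $c>0$ with $|\{\Theta_u>t\}\cap B_{1/2}|\ge ct^{-\varepsilon_*}$ for all $t\ge1$.*

The usual form of the estimate follows by applying (a) to $u+\|u\|_\infty$.

**Corollary 2.**

*(i) The radial bound $n/(1+(n-1)K)$ is sharp if and only if $(n-2)^2K\le4$. In particular, it is never sharp for $n\ge4$.*

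*(ii) For $n=3$ and $K\ge4$,*
$$\varepsilon_*=\frac{K+10-\sqrt{K^2+20K+4}}{2(K+2)}.$$

*(iii) $K^{n-1}\varepsilon_*\to n(n-1)^n$ as $K\to\infty$. Thus Mooney's conjecture is true.*

**Theorem 3.** *Let $p_0=n\varepsilon_*/(n-2\varepsilon_*)$.*

*(a) Every nonnegative supersolution in $B_1$ satisfies*
$$|\{u>s\}\cap B_{1/2}|\le C(n,K)\Big(s^{-1}\inf_{B_{1/2}}u\Big)^{p_0}\qquad(s>0).$$
*Hence $p_*\ge p_0$.*

*(b) For $n=2$, $p_*=2/(K-1)$. For $n=3$ and $K\le4$, $p_*=3/(2K-1)$.*

*(c) In every dimension, $K^{n-1}p_*\to n(n-1)^n$ as $K\to\infty$.*

No novelty is claimed for the value of $\varepsilon_*$ in the cases covered by [LD]. We do not determine $p_*$ exactly when $(n-2)^2K>4$. All sharpness statements concern supersolutions.

### Method and credits

Parviainen and Vázquez [PV] observed that a nondivergence equation acts on radial functions as a one-dimensional weighted divergence-form equation in a fictitious dimension $d$. This yields both explicit solutions and a conservation law. For the normalized $p$-Laplacian, $d=1+(n-1)/(p-1)$. On radial functions with convex decreasing profile, $\mathcal M^-$ is a multiple of that operator with $p-1=1/K$, so $d=d_1$. (For Pucci's operators this number is classical; see [CL].)

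The radial solution $w'(r)=-r^{1-d}$ has Hessian eigenvalues $t(d-1,-1,\dots,-1)$, where $t=r^{-d}$, and the set $\{t>T\}$ has volume $|B_1|T^{-n/d}$. We use this solution in Section 7. The laminates of Section 5 follow a similar rule for each eigenvalue separately: as $\log t$ increases, an eigenvalue $-t$ turns into $(d-1)t$ at rate $1/d$. We let $d$ vary and allow up to $m$ eigenvalues to be positive. As in the radial case, the problem becomes a one-dimensional weighted divergence-form equation, with the number of positive eigenvalues in place of the radius. Its conservation laws give the estimate, and its first Dirichlet eigenfunction gives the example.

Several tools come from elsewhere.

- The use of contact sets after gluing to a paraboloid follows [M].
- Integrating truncated determinants against a power weight goes back to work on the Burkholder function [BM].
- Staircase laminates go back to Faraco [F].
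- Chen, Trudinger and Wang [CTW] use the last two tools to prove Pucci's conjecture on a different exponent, that of the right-hand side in the Aleksandrov maximum principle. A tridiagonal matrix of the form (1) below, and stopped laminates like those of Section 5, appear in their work.
- Section 4 adapts Hajłasz's proof of the Sobolev embedding [H].

We use the following standard facts [CC, CIL]. Supersolutions satisfy the minimum principle and are preserved by minima, locally uniform limits and inf-convolution. Their Hessians lie in $\mathcal C$ at points of twice differentiability. A $C^{1,1}$ function with Hessian in $\mathcal C$ almost everywhere is a supersolution. The Dirichlet problem for $\mathcal M^-(D^2w)=0$ on an annulus is solvable and obeys comparison, and nonnegative solutions satisfy Harnack's inequality.

## 2. The one-dimensional equation

Fix $b>0$ and $d=1+b$. For sequences indexed by $j\in\{0,\dots,n\}$ define
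$$(Lh)_j=\frac{n-j}{d}(h_{j+1}-h_j)+\frac{jb}{d}(h_{j-1}-h_j).\tag{1}$$
This operator has divergence form. With $\omega_j=\binom njb^{-j}$ and $a_j=\omega_j(n-j)/d$,
$$\omega_j(Lh)_j=a_j(h_{j+1}-h_j)-a_{j-1}(h_j-h_{j-1}).$$

Put $P_j(\tau)=(1+b\tau)^j(1-\tau)^{n-j}$. Since
$$P_{j+1}-P_j=\frac{d\,\tau P_j}{1-\tau},\qquad P_{j-1}-P_j=-\frac{d\,\tau P_j}{1+b\tau},$$
we obtain the conservation law
$$(LP)_j+\tau P_j'=0.\tag{2}$$
For $0\le j\le n-1$ and $0<\varepsilon<1$ define
$$h_j(\varepsilon)=-\int_0^1\tau^{-\varepsilon}P_j'\,d\tau=1-\varepsilon\int_0^1\tau^{-1-\varepsilon}(P_j-1)\,d\tau.\tag{3}$$
The two expressions agree by integration by parts, since $P_j(0)=1$ and $P_j(1)=0$.

**Lemma 4.** *Let $1\le m\le n-1$ and $b=b_m$.*

*(i) $h_m$ has exactly one zero $\varepsilon_m\in(0,1)$, and $h_m>0$ on $(0,\varepsilon_m)$.*

*(ii) At $\varepsilon=\varepsilon_m$ we have $h_0>\dots>h_{m-1}>h_m=0$, and $(Lh)_j=-\varepsilon_mh_j$ for $j<m$.*

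*(iii) If $0<\varepsilon\le\varepsilon_m$ and $T\ge1$, then $\varepsilon\int_1^Tt^{\varepsilon-1}P_m(1/t)\,dt\le T^\varepsilon$.*

*Proof.* The function $P_m$ is strictly log-concave on $[0,1)$, and $P_m'(0)=(K-1)(n-m)>0$. So there is $\tau_0\in(0,1)$ with $P_m'>0$ on $[0,\tau_0)$ and $P'_m<0$ on $(\tau_0,1)$. Consequently
$$\tau_0^\varepsilon h_m(\varepsilon)=-\int_0^1(\tau_0/\tau)^\varepsilon P_m'\,d\tau$$
is strictly decreasing in $\varepsilon$. It tends to $1$ as $\varepsilon\to0$ and to $-\infty$ as $\varepsilon\to1$. This proves (i).

For (ii), $P_j$ increases strictly with $j$ on $(0,1)$, so $h_j$ decreases strictly. Applying $L$ to the second expression in (3) and using (2) gives
$$(Lh)_j=\varepsilon\int_0^1\tau^{-\varepsilon}P_j'\,d\tau=-\varepsilon h_j.$$

For (iii), let
$$g(T)=T^\varepsilon-\varepsilon\int_1^Tt^{\varepsilon-1}P_m(1/t)\,dt=1-\varepsilon\int_1^Tt^{\varepsilon-1}\big(P_m(1/t)-1\big)\,dt .$$
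By the shape of $P_m$, the function $g$ first increases and then decreases. Since $g(1)=1$ and $g(\infty)=h_m(\varepsilon)\ge0$, we have $g\ge0$. ∎

*Proof of Corollary 2.* For $m=1$, Lemma 4(ii) gives $\varepsilon_1=n/d_1$, which is the radial bound. This settles (i) for $n=2$.

Let $n\ge3$, $m=2$ and $x=d_2\varepsilon_2$. Lemma 4(ii) reads
$$(n-x)h_0=nh_1,\qquad(n-1+b_2-x)h_1=b_2h_0.$$
So $x<n$, and $x$ is a root of $q(y)=(n-y)(n-1-y)-b_2y$. Since $q(n)<0$, it is the smaller root. The number $d_2\varepsilon_1=nd_2/d_1$ is also less than $n$, and expansion gives
$$q(d_2\varepsilon_1)=-\frac{n(n-1)K(K-1)\big((n-2)^2K-4\big)}{4d_1^2}.$$
Hence $\varepsilon_2<\varepsilon_1$ exactly when $(n-2)^2K>4$. This proves (i). Solving $q=0$ for $n=3$ gives (ii).

For (iii), let $K\to\infty$. Uniformly for $0<\varepsilon\le\frac12$,
$$\int_0^1\tau^{-1-\varepsilon}(P_m-1)\,d\tau=b_m^m\,\mathrm B(m-\varepsilon,n-m+1)+O(b_m^{m-1}),$$
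where $\mathrm B$ is the beta function. Thus $h_m(\frac12)<0$ for large $K$, so $\varepsilon_m<\frac12$. At $\varepsilon=\varepsilon_m$ the left side equals $1/\varepsilon_m$. Therefore $\varepsilon_m\to0$ and
$$\varepsilon_m\sim m\binom nm b_m^{-m}.$$
For large $K$ the minimum is at $m=n-1$, where $b_m=K/(n-1)$. ∎

## 3. Proof of Theorem 1(a)

In Sections 3 and 4 we write $\varepsilon=\varepsilon_*$.

**Lemma 5.** *If $M\in\mathcal C$, $M\ge-\theta I$ and $0<\theta\le T$, then*
$$\varepsilon\int_\theta^Tt^{\varepsilon-1}\det(I+M/t)\,dt\le T^\varepsilon .$$

*Proof.* If $M\le0$, the determinant is at most $1$ and the claim is clear. Otherwise $M$ has $m$ positive eigenvalues, with $1\le m\le n-1$. Let $-a$ be the mean of the other $n-m$ eigenvalues, so that $0<a\le\theta$. Since $M\in\mathcal C$, the mean of the positive eigenvalues is at most $b_ma$.

The arithmetic–geometric mean inequality, applied to each group, gives $\det(I+M/t)\le P_m(a/t)$ for $t\ge\theta$, with $b=b_m$. Enlarge the interval of integration to $[a,T]$, on which $P_m(a/t)\ge0$. Then rescale and apply Lemma 4(iii). ∎

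**Proposition 6.** *Let $v=\phi-|x|^2/2$ be a supersolution in $\mathbb R^n$, with $\phi\ge-1$ and $\phi=0$ outside $B_1$. Let $G_t$ be the set of points where a paraboloid with Hessian $-tI$, lying below $v$ in $\mathbb R^n$, touches $v$. Then*
$$|\mathbb R^n\setminus G_T|\le C_1T^{-\varepsilon}\quad(T\ge2),\qquad C_1=\Big(2+\frac n{1-\varepsilon}\Big)|B_4|.$$

*Proof.* Assume first that $\phi$ is semiconcave, but require only that it vanish outside $B_2$. The sets $G_t$ are closed and increase with $t$. For $t\ge2$, a point lies in $G_t$ exactly when it minimizes
$$\phi+\tfrac{t-1}2|\cdot-y|^2$$
for some $y$. If $|y|\ge4$, then $y$ itself is a minimizer, so $G_t\supset\mathbb R^n\setminus B_4$. If $|y|<4$, a minimizer either lies in $\overline B_2$ or equals $y$, so it lies in $B_4$.

At points of $G_t$, the function $\phi$ is touched from both sides by paraboloids of fixed opening. Hence $D\phi$ exists and is Lipschitz on $G_t$. By the previous paragraph, the image of $G_t\cap B_4$ under $x\mapsto x+D\phi(x)/(t-1)$ contains $B_4$. Almost everywhere on $G_t$ this map has differential $(tI+M)/(t-1)\ge0$, where $M=D^2v$ is the Aleksandrov Hessian. The area formula gives
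$$\Big(1-\frac nt\Big)|B_4|\le\Big(1-\frac1t\Big)^n|B_4|\le\int_{G_t\cap B_4}\det(I+M/t)\,dx.\tag{4}$$

Let $\theta(x)=\inf\{t\ge2:x\in G_t\}$. Almost everywhere on $G_T$ we have $M\in\mathcal C$ and $M\ge-\theta I$. Multiply (4) by $\varepsilon t^{\varepsilon-1}$ and integrate over $2<t<T$. By Fubini's theorem and Lemma 5,
$$\Big(T^\varepsilon-2-\frac n{1-\varepsilon}\Big)|B_4|\le\int_{G_T\cap B_4}\int_{\theta(x)}^T\varepsilon t^{\varepsilon-1}\det(I+M/t)\,dt\,dx\le T^\varepsilon|G_T\cap B_4|.$$
This is the claimed bound.

For general $\phi$, let $\phi_k(x)=\min_z(\phi(z)+k|x-z|^2)$ for $k\geq1$. These functions are semiconcave, are at least $-1$, vanish outside $B_2$, and converge uniformly to $\phi$. The condition $D^2\phi-I\in\mathcal C$ is translation invariant, so it passes to $\phi_k$. If $x\in G_T(\phi_k)$ for infinitely many $k$, the corresponding points $y_k$ are bounded, and so $x\in G_T(\phi)$. Fatou's lemma completes the proof. ∎

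**Lemma 7.** *Let $u\ge0$ be a supersolution in $B_1$ with $\inf_{B_{1/2}}u\le1$. There are $A=A(n,K)$ and $v$ as in Proposition 6 such that $A(v+\frac9{32})\le u$ in $B_1$, with equality in $B_{1/2}$.*

*Proof.* In the annulus $\{\frac12<|x|<\frac78\}$, replace $u$ by the solution of $\mathcal M^-=0$ with the same boundary values. The resulting function $w$ satisfies $0\le w\le u$. It is a supersolution, because a test function touching $w$ from below at a boundary point of the annulus also touches $u$.

The minimum principle gives $\min_{\partial B_{5/8}}w\le1$. Harnack's inequality in the annulus then gives $w\le C_0(n,K)$ on $\partial B_{5/8}$.

Let $\Pi=\frac A2(\frac9{16}-|x|^2)$, with $A$ so large that $\Pi>C_0$ on $\partial B_{5/8}$. Define
$$V=w\ \text{ in }B_{5/8},\qquad V=\min(w,\Pi)\ \text{ in }B_1\setminus B_{5/8},\qquad V=\Pi\ \text{ outside }B_1.$$
Then $V=w$ near $\partial B_{5/8}$ and $V=\Pi$ outside $B_{3/4}$, so $V$ is a supersolution in $\mathbb R^n$. Also $V\ge0$ in $B_{3/4}$. Take $\phi=(V-\Pi)/A\geq-\frac9{32}$, so that $V=A(v+\frac9{32})$. ∎

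In the setting of Lemma 7 we have $\Theta_u\le At$ on $G_t\cap B_{1/2}$. Proposition 6 and homogeneity in $u$ prove Theorem 1(a). ∎

## 4. Proof of Theorem 3(a) and (b)

Let $v$ be as in Lemma 7 and put $\mu(t)=\sup_{G_t}v$. For $x\in G_t$ and any $z$,
$$v(x)\le\tfrac12\big(v(x+z)+v(x-z)\big)+\tfrac t2|z|^2.\tag{5}$$
Since $v\le0$ outside $B_1$, taking $|z|=2$ shows that $\mu(2)\le4$.

Let $t\geq 2$ and $x\in G_{2t}$, and choose $r$ with $|B_r|=3C_1t^{-\varepsilon}$. By Proposition 6 there is $z\in B_r$ such that both $x+z$ and $x-z$ lie in $G_t$. So (5) gives
$$\mu(2t)\le\mu(t)+Ct^{1-2\varepsilon/n}.$$
Since $2\varepsilon<n$, summing over dyadic $t$ yields $\mu(t)\le Ct^{1-2\varepsilon/n}$. Therefore
$$|\{v>Ct^{1-2\varepsilon/n}\}|\le C_1t^{-\varepsilon}\qquad(t\ge2),$$
which proves (a).

The functions $\min(|x|^{2-d_1},k)$ are supersolutions, so $p_*\le n/(d_1-2)$. When $\varepsilon_*=n/d_1$, this bound equals $p_0$. Now (b) follows from Corollary 2(i). ∎

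## 5. Realizing the one-dimensional equation by Hessians

In this section, cubes are open and parallel to a fixed orthonormal frame $e_1,\dots,e_n$.

**Lemma 8.** *There is $\kappa=\kappa(n)$ with the following property. Let $Q$ be a cube of side $\ell$, let $t>0$ and $0<\delta<\frac12$, and suppose that*
$$X=\alpha_1X_1+\alpha_2X_2,\qquad\alpha_1+\alpha_2=1,\qquad\alpha_1,\alpha_2\ge\delta,$$
*where $X_1-X_2=c\,e_i\otimes e_i$ and $0<c\le t/\delta$. Then there is $\psi\in C_c^{1,1}(Q)$ such that:*

- *$|D\psi|\le\delta t\ell$, and $X+D^2\psi\le X_1+\delta tI$ almost everywhere;*
- *for $k=1,2$, we have $X+D^2\psi=X_k$ on finitely many disjoint cubes of side at least $\delta^\kappa\ell$ and total volume at least $(1-\delta)\alpha_k|Q|$.*

*Proof.* Rescale so that $\ell=t=1$. Let $f$ be $1$-periodic and $C^{1,1}$, with $f''=\alpha_2c$ on $(0,\alpha_1)$, $f''=-\alpha_1c$ on $(\alpha_1,1)$, and $|f|,|f'|\le c$. Let $\chi\in C_c^\infty(Q;[0,1])$ equal $1$ on the concentric cube of side $1-\delta/(4n)$, with $|D\chi|\le C\delta^{-1}$ and $|D^2\chi|\le C\delta^{-2}$.

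Put $\psi=\nu^{-2}\chi(x)f(\nu x_i)$ with $\nu=C_n\delta^{-4}$. Then
$$D^2\psi=\chi f''(\nu x_i)\,e_i\otimes e_i+O(\delta^{-3}/\nu),$$
and the first assertion holds if $C_n$ is large.

The inner cube is cut into slabs, on which $X+D^2\psi$ equals $X_1$ or $X_2$. The complete slabs have width at least $\delta/\nu$, and those of type $k$ have total volume at least $(1-\delta/2)\alpha_k$. Fill them with cubes of side $\delta^2/(2n\nu)$, losing a fraction at most $\delta/2$. ∎

Fix $b>0$, $d=1+b$ and $1\le m\le n-1$. For $S\subset\{1,\dots,n\}$, let $E_S$ be the diagonal matrix with entries $b$ on $S$ and $-1$ elsewhere.

Let $0<\gamma\le\frac12$ and $t'=t/(1-\gamma)$. A **round** is the following random procedure, starting from $tE_S$ with $|S|<m$. Visit the diagonal entries in order, and replace each by $bt'$ or $-t'$ so that its mean is unchanged. Thus:

- a negative entry becomes positive with probability $\alpha=\gamma/d$;
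- a positive entry becomes negative with probability $\beta=\gamma b/d$.

Stop immediately if $m$ entries are positive, and call this outcome *killed*. Every other outcome is *live*, and equals $t'E_{S'}$ with $|S'|<m$.

Every matrix that occurs has at most $m$ positive entries, each at most $bt'$. Its other entries are at most $-t=-(1-\gamma)t'$.

Let $\delta\le\min(\alpha,\beta)$. Each split has $c=dt'\le t/\delta$, so we may apply Lemma 8 successively, at most $n$ times, starting in a cube $Q$ of side $\ell$. This gives $\psi\in C_c^{1,1}(Q)$ with the following properties.

**(R1)** At almost every point, $tE_S+D^2\psi\le t'(E_{S'}+2\gamma I)$ for some $S'$ with $|S'|=m$.

**(R2)** Each outcome is the value of $tE_S+D^2\psi$ on finitely many disjoint cubes of side at least $\delta^{n\kappa}\ell$. Their volume fraction is at least $(1-\delta)^n$ times the probability of that outcome.

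**(R3)** $|D\psi|\le n\delta t\ell$.

The rest of $Q$ has volume fraction at most $n\delta$, and we call it *discarded*.

## 6. Proof of Theorem 1(b)

Choose $m$ with $\varepsilon_m=\varepsilon_*=:\varepsilon$, and let $b=b_m$. Then $E_{S'}\in\mathcal C$ whenever $|S'|=m$. Let $h_j$ be as in Lemma 4(ii).

Fix a large integer $k_0$. Start with $U_{k_0}=-k_0|x|^2/2$ and one live cube inside $B_{1/2}$, on which the Hessian is $k_0E_\emptyset$. Obtain $U_{k+1}$ from $U_k$ by performing a round in every live cube, with
$$t=k,\qquad\gamma=\frac1{k+1},\qquad t'=k+1,\qquad\delta=k^{-3}.$$
Killed cubes and discarded sets are never changed again.

By (R3), $U_k$ converges in $C^1$ to a function $U$. By (R1) and $2\gamma t'=2$, each $U_k-|x|^2$ is a supersolution. Hence so is $u=U-|x|^2$.

Let $V_k$ be the total volume of the live cubes at time $k$. Let $H_k=\sum h_{|S|}|Q|$, summed over the live cubes $Q$, where $kE_S$ is the Hessian on $Q$. Then $H_k\asymp V_k$.

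In a round starting with $j<m$ positive entries, two or more sign changes have probability $O(\gamma^2)$. Killed outcomes carry the value $h_m=0$. So the expected value of $h$ after the round is
$$h_j+\gamma(Lh)_j+O(\gamma^2)=\big(1-\varepsilon/k+O(k^{-2})\big)h_j.$$
By (R2), volume fractions differ from probabilities by $O(\delta)$. Hence
$$H_{k+1}=\big(1-\varepsilon/k+O(k^{-2})\big)H_k,$$
and $V_k\asymp k^{-\varepsilon}$ if $k_0$ is large.

The volume discarded in rounds $k,k+1,\dots$ is at most $\sum_{i\ge k}ni^{-3}V_i\le V_k/2$. Since $V_i\to0$, the cubes killed in these rounds have total volume at least $V_k/2\ge ck^{-\varepsilon}$. On each of them $u$ is a quadratic polynomial. Since $m\le n-1$, its Hessian has an eigenvalue less than $-k$. Thus $\Theta_u>k$ on these cubes. ∎

## 7. Proof of Theorem 3(c)

The lower bound follows from $p_*\ge p_0\ge\varepsilon_*$ and Corollary 2(iii). The case $n=2$ follows from part (b). It remains to prove the upper bound for $n\ge3$.

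To make $u$ itself large, the Hessian must grow faster than the inverse square of the length scale. The radial solution in fictitious dimension $d$ achieves this: it multiplies the Hessian by $2^d$ while only halving the radius. We use rounds to recycle the shell that it leaves behind.

Fix $0<\gamma<\frac13$ and let $K\to\infty$. Implicit constants depend only on $n$ and $\gamma$. Put
$$m=n-1,\qquad b=\frac{(1-3\gamma)K}{n-1}-3\gamma,\qquad d=1+b,$$
$$\delta=K^{-n},\qquad\rho=K^{-2n},\qquad N=\lceil\log^2K\rceil .$$
The choice of $b$ ensures that
$$E_{S'}+3\gamma I\in\mathcal C\qquad\text{whenever }|S'|=n-1.\tag{6}$$

**Step 1: returning to a negative definite matrix.** Start from $tE_{\{1\}}$ and perform at most $N$ rounds. Stop when killed, or when a round ends with $S=\emptyset$. Call the latter event *success*. We claim that the probability of not succeeding is at most $(1+o(1))\eta$, where
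$$\eta=(1-\gamma)^{-n^2}(n-1)\,b^{2-n}.$$

From any live state, a round ends in success with probability at least $(\gamma/2)^n$. So the probability of being undecided after $N$ rounds is at most $e^{-cN}=o(\eta)$. The probability of at least $n-1$ upward sign changes is at most $(nN/d)^{n-1}=o(\eta)$.

Any other failure requires the first $n-2$ sign changes all to be upward. Suppose that $j\ge1$ entries are positive at some moment. Every block of $n$ consecutive updates visits each entry once. So the next sign change is upward with probability at most
$$\sum_{i\ge0}(1-\beta)^{ij}(n-j)\alpha=\frac{(n-j)\alpha}{1-(1-\beta)^j}\le(1-\gamma)^{-n}\,\frac{n-j}{jb}.$$
Here we used $1-(1-\beta)^j\ge j\beta(1-\beta)^{j-1}$. The product of these bounds over $j=1,\dots,n-2$ is at most $\eta$, which proves the claim.

**Step 2: the basic cell.** On $B_1$ let $s=\max(|x|,\frac12)^{-d}$. Let $w$ be the radial $C^{1,1}$ function with $w=-|x|^2/2$ outside $B_1$ and $w'(r)=-rs$ inside. Then $D^2w=-sI$ in $B_{1/2}$. In the shell $\frac12<|x|<1$ we have $D^2w=sE_{\{1\}}$, in any frame with $e_1=x/|x|$. In particular $D^2w\in\mathcal C$.

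Fill the shell, up to volume $O(\rho)$, with grid cubes of side $\rho$. On such a cube, with centre $x_0$ and $s_0=s(x_0)$,
$$\|D^2w-D^2w(x_0)\|\le Cd^2\rho\,s_0\le\gamma s_0,\qquad|\log s-\log s_0|\le1.\tag{7}$$
Fill this cube, up to a fraction $O(\rho)$, with cubes of side $\rho^2$ parallel to a frame with $e_1=x_0/|x_0|$. In each of these, realize Step 1 as in Section 5, starting from the constant matrix $s_0E_{\{1\}}$. Add all the resulting perturbations to $w$ and call the sum $W$.

By (R1), (6) and (7), $D^2W\in\mathcal C$ almost everywhere. On the successful cubes, $D^2W\le-\frac{s_0}2I$. These cubes have side at least $\rho^2\delta^{n\kappa N}$. The fraction discarded during the rounds is at most $nN\delta=o(\eta)$.

Next, fill each successful cube with disjoint balls. Inscribe a ball, fill the remainder up to a fraction $O(\rho)$ with cubes smaller by the factor $\rho$, and repeat $N$ times. The uncovered fraction is at most $e^{-cN}+O(N\rho)=o(\eta)$.

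Together with $B_{1/2}$, this gives finitely many disjoint balls $B^i\subset B_1$ of radii $r_i$, and numbers $t_i>0$, such that
$$D^2W\le-t_iI\quad\text{and}\quad\log t_i\ge\log s-2\quad\text{on }B^i,$$
$$\log(1/r_i)=O(\log^3K),\qquad\sigma:=1-\sum_ir_i^n\le(1+o(1))(1-2^{-n})\eta.$$
The mean of $\log s$ over $B_1$ is $(1-2^{-n})d/n$, and $0\le\log s\le d$. Since $n\ge3$, we have $\sigma\to0$. Therefore
$$\sum_ir_i^n\log(t_ir_i^2)\ge(1-2^{-n})\frac dn-\sigma d-O(\log^3K)=(1-o(1))(1-2^{-n})\frac dn .$$
Take $p=(1+\gamma)n\eta/d$. Using $e^y\ge1+y$, we find that for large $K$
$$Z:=\sum_ir_i^n(t_ir_i^2)^p\ \ge\ 1-\sigma+p\sum_ir_i^n\log(t_ir_i^2)\ >\ 1.$$

**Step 3: iteration.** The function $\varphi=W+|x|^2/2$ is $C^{1,1}$ and vanishes outside $B_1$. Suppose that $u$ is a $C^{1,1}$ supersolution with $D^2u\le-tI$ on $B_r(z)$. Then
$$u+tr^2\varphi\big((x-z)/r\big)$$
has Hessian at most $tD^2W((x-z)/r)$ on that ball, so it is again a supersolution. Its Hessian is at most $-tt_iI$ on disjoint sub-balls of radii $rr_i$.

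Start from $u_0=1-|x|^2/2$ and the ball $B_{1/4}$ with $t=1$. At each stage, apply this operation in every current ball. After $k$ stages we obtain a supersolution $u_k$ and disjoint balls with
$$\sum r^n(tr^2)^p=4^{-n-2p}Z^k.$$
Since $u_k=u_0$ outside $B_{1/4}$, we have $\inf_{B_{1/2}}u_k\le1$, and $u_k\ge0$ in $B_1$ by the minimum principle. On each ball $B_r(z)$, the function $u_k+\frac t2|x-z|^2$ is concave, so $u_k\ge\frac t2(r^2-|x-z|^2)$. Hence
$$\int_{B_{1/2}}u_k^p\ge cZ^k\to\infty .$$
Thus $p_*\le p$ for large $K$, and
$$\limsup_{K\to\infty}K^{n-1}p_*\le(1+\gamma)(1-\gamma)^{-n^2}(1-3\gamma)^{1-n}\,n(n-1)^n .$$
Letting $\gamma\to0$ completes the proof. ∎
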